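\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\LL}{\mathcal L}
\newcommand{\TT}{\mathcal T}
\newcommand{\BB}{\mathcal B}
\newcommand{\CC}{\mathcal C}
\newcommand{\D}{\mathbb D}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\DeclareMathOperator{\re}{Re}

\title{Isometries of Teichm\"uller Spaces of Riemann Surface Laminations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\LL$ be a compact connected lamination by hyperbolic Riemann surfaces, with no closed leaf of genus two. We prove that every isometry of its Teichm\"uller space is induced by a diffeomorphism of $\LL$. This establishes Royden's theorem for the universal hyperbolic solenoid. We also show that Royden's theorem for the asymptotic Teichm\"uller space of the ladder surface is independent of ZFC.
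\end{abstract}

\maketitle

\section{Introduction}

Let $\TT(\LL)$ be Sullivan's Teichm\"uller space of a compact hyperbolic lamination $\LL$, with its Teichm\"uller metric \cite{Su}. A diffeomorphism $h:\LL\to\LL'$ induces an isometry $h_*:\TT(\LL)\to\TT(\LL')$. We call a self-diffeomorphism \emph{trivial} if it preserves each leaf and has there a lift to the disc that extends to the identity of the circle. Trivial diffeomorphisms act as the identity.

When $\LL$ is a single closed surface, Royden proved that there are no other isometries \cite{Ro}. His theorem was extended to surfaces of finite type by Earle and Kra \cite{EK}. For biholomorphic maps it was extended to surfaces of infinite type by Markovi\'c \cite{Ma}, following Earle and Gardiner \cite{EG}.

The basic lamination with noncompact leaves is the \emph{universal hyperbolic solenoid} $\mathcal S$, the inverse limit of all finite unbranched covers of a closed surface of genus at least two. The Teichm\"uller spaces of these covers have dense union in $\TT(\mathcal S)$. Whether Royden's theorem holds for $\TT(\mathcal S)$ has been an open problem; see \v Sari\'c's survey \cite{Sa2}. We solve it as a case of a general theorem.

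\begin{theorem}\label{thm:main}
Let $\LL$ and $\LL'$ be compact connected hyperbolic laminations without closed leaves of genus two. Let $F$ be an isometry from a nonempty connected open subset of $\TT(\LL)$ onto an open subset of $\TT(\LL')$. Then $F$ is the restriction of $h_*$ for a diffeomorphism
\[
h:\LL\to\LL',
\]
which is unique up to a trivial diffeomorphism.
\end{theorem}

The isometry is not assumed to be holomorphic or differentiable, and $h$ may reverse the orientation of the leaves.

\begin{corollary}\label{cor:solenoid}
The isometry group of $\TT(\mathcal S)$ is the extended mapping class group of $\mathcal S$. Its group of biholomorphic automorphisms is the mapping class group of $\mathcal S$.
\end{corollary}

\begin{proof}
The solenoid is connected and its leaves are discs, so Theorem~\ref{thm:main} applies. The Kobayashi and Teichm\"uller metrics of $\TT(\mathcal S)$ coincide \cite{Sa1}, so biholomorphic automorphisms are isometries.
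\end{proof}

Our second application concerns the asymptotic Teichm\"uller space $AT(R)$ of Earle, Gardiner and Lakic \cite{EGL}. It parametrizes quasiconformal deformations of a surface $R$ modulo asymptotically conformal ones, and the description of its automorphisms is another open case of Royden's theorem; see \cite{FM}. The space depends only on the ends of $R$. We therefore call an automorphism \emph{geometric} if it is induced by a quasiconformal homeomorphism between complements of compact sets, taking neighborhoods of infinity to neighborhoods of infinity.

\begin{theorem}\label{thm:ladder}
Let $R$ be the ladder surface, that is, the infinite cyclic cover of a closed surface of genus two dual to a nonseparating curve.
\begin{enumerate}
\item In any model of ZFC in which all automorphisms of $\mathcal P(\N)/\mathrm{fin}$ are trivial, every biholomorphic automorphism of $AT(R)$ is geometric.
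\item Under the continuum hypothesis, $AT(R)$ has a biholomorphic automorphism that is not geometric.
\end{enumerate}
Hence, if ZFC is consistent, it does not decide whether all automorphisms of $AT(R)$ are geometric.
\end{theorem}

The closest earlier result is Markovi\'c's theorem that complex-linear isometries between the spaces $Q(L)$ of integrable holomorphic quadratic differentials come from conformal maps \cite{Ma}. It does not apply directly, for two reasons. The derivative of an isometry, once it is known to exist, is only real-linear. Moreover, the cotangent space $W(\LL)$ consists of measures that may be spread over uncountably many leaves. The leaves, their points and the transverse topology all have to be recovered from the norm. This is the content of the next theorem.

\begin{theorem}\label{thm:linear}
Let $\LL$ and $\LL'$ be compact hyperbolic laminations without closed leaves of genus two. Let $T:W(\LL)\to W(\LL')$ be the adjoint of a surjective real-linear isometry of tangent spaces. There is a diffeomorphism $h:\LL\to\LL'$, conformal or anticonformal on each connected component, such that for every leaf $L$
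\[
T|_{Q(L)}=c_L\,h_*,\qquad |c_L|=1 .
\]
\end{theorem}

\subsection{Idea of the proof}

We use the method by which Jia classified totally geodesic submanifolds of dimension at least three in $\TT_{g,n}$ \cite{Ji}. He shows that a norm-one projection on a space of quadratic differentials averages over the fibers of the map defined by ratios of elements of its range. He then reads off a branched cover from these fibers.

An isometry $T:Q(L)\to Q(L')$ also gives a norm-one projection, namely the projection of $Q(L)\oplus_1Q(L')$ onto the graph of $T$. The fibers of its ratio map pair points of $L$ with points of $L'$. To handle real-linear maps, we run this argument on the unit tangent bundles.

Before this can be done, the spaces $Q(L)$ must be located inside $W(\LL)$. We show that they are the minimal $\ell^1$-summands with the Radon--Nikodym property. Afterwards, the Bergman kernels of the leaves show that the pairing of points is continuous. Finally, we let the base point vary. The conformal maps between leaves then move holomorphically, and Hurwitz's theorem forces their boundary values to respect the markings.

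\medskip
\textbf{Where the hypotheses enter.} Genus two is excluded only so that quadratic differentials separate triples of points on every leaf. Some such condition is needed for uniqueness, because the hyperelliptic involution acts trivially on $\TT_2$. Connectedness serves only to make the orientation behavior of $h$ constant. Metrizability of $\LL$ is not assumed, and Theorem~\ref{thm:ladder} relies on this.

We do not prove that the Kobayashi and Teichm\"uller metrics agree for every lamination. For this reason our conclusions about arbitrary biholomorphic maps are limited to the solenoid and the ladder.

\subsection{Related work}

The mapping class group of $\mathcal S$ was studied by Odden \cite{Od} and by Markovi\'c and \v Sari\'c \cite{MS}. Benirschke and Serv\'an classified isometric embeddings between finite-dimensional Teichm\"uller spaces \cite{BS}. The projection lemma of \cite{Ji} is a version for subspaces of a theorem of Douglas \cite{Do}. Applied to a graph, it recovers the equimeasurability theorem of Plotkin and Rudin \cite{Ru}, on which \cite{Ma} is based.

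The set-theoretic inputs to Theorem~\ref{thm:ladder} are theorems of Shelah \cite{Sh} and Brian \cite{Br}, stated in Section~5. The conclusion parallels the independence phenomenon for automorphisms of the Calkin algebra \cite{PW,Fa}.

\subsection{Organization of the paper}

Section~2 describes the tangent and cotangent spaces and proves the projection lemma. Section~3 proves Theorem~\ref{thm:linear} by recovering in turn the leaves, the points and the topology. Sections~4 and~5 prove Theorems~\ref{thm:main} and~\ref{thm:ladder}. The appendix shows that isometries are continuously differentiable.

\section{Background and preliminaries}

\subsection{The Teichm\"uller space of a lamination}

A \emph{compact hyperbolic lamination} is a compact Hausdorff space $\LL$ covered by boxes $U\times\Theta$, with $U$ a disc. The transition maps have the form $(z,\theta)\mapsto(a_\theta(z),\tau(\theta))$, with $a_\theta$ holomorphic. We require that every leaf be covered by $\D$ and that the leafwise Poincar\'e metric be continuous. For metrizable $\LL$ the continuity is automatic \cite{Ca}. By compactness, the injectivity radius of the leaves is bounded below. The word \emph{smooth} means smooth along leaves, with all leafwise derivatives continuous on $\LL$.

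Let $\Xi$ be the leafwise unit tangent bundle. It is compact, and a point $\xi\in\Xi$ is the same as a holomorphic universal covering $u_\xi:\D\to L$ of a leaf. The group $G=\operatorname{Aut}(\D)$ acts continuously by $u_{\xi\gamma}=u_\xi\circ\gamma$. For a tensor $\mu$ we write $\mu_\xi=u_\xi^*\mu$.

Let $\CC$ be the Banach space of continuous Beltrami differentials on $\LL$. Let $\BB\subset\CC$ consist of the harmonic ones, for which $\mu_\xi=(1-|z|^2)^2\overline{\psi}$ with $\psi$ holomorphic. The formula
\[
(\beta\mu)_\xi(z)=\frac3\pi(1-|z|^2)^2\int_\D\frac{\mu_\xi(\zeta)}{(1-\bar z\zeta)^4}\,dA(\zeta)
\]
defines a projection $\beta:\CC\to\BB$ of norm at most $3$. For $\|\mu\|_\infty<1$, let $w$ be a quasiconformal map of the sphere with coefficient $\mu_\xi$ on $\D$ and $0$ elsewhere. With $Sw$ its Schwarzian derivative, put
\[
\Phi(\mu)_\xi(z)=-\tfrac12(1-|z|^2)^2\,\bar z^{-4}\,Sw(1/\bar z).
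\]
The Bers map $\Phi$ is holomorphic with values in $\BB$, and
\begin{equation}\label{eq:bers}
\|\Phi(\mu)\|_\infty\le3\|\mu\|_\infty,\qquad d\Phi_0=\beta,\qquad \Phi(v)=v\quad(v\in\BB,\ \|v\|_\infty<1).
\end{equation}

The space $\TT(\LL)$ is the set of smooth $\mu$ with $\|\mu\|_\infty<1$, modulo equality of $\Phi(\mu)$. Two coefficients are equivalent exactly when they differ by a trivial diffeomorphism. The Teichm\"uller distance is
\[
d([\mu],[\nu])=\inf\operatorname{artanh}\Bigl\|\frac{\mu-\nu}{1-\bar\mu\nu}\Bigr\|_\infty ,
\]
where one representative may be kept fixed. The map $\Phi$ identifies $\TT(\LL)$ with a domain in $\BB$. Each smooth $\mu$ defines a hyperbolic lamination $\LL_\mu$, and the change of base point $\TT(\LL_\mu)\to\TT(\LL)$ is a biholomorphic isometry. These facts are the classical Ahlfors--Bers theory \cite{GL}, applied to the continuous family $(\mu_\xi)$; see \cite{Su,Sa2}.

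The tangent space at the base point is $\BB$, with the Teichm\"uller norm
\[
\|v\|=\inf\{\|\mu\|_\infty:\beta\mu=v\},\qquad \|v\|\le\|v\|_\infty\le3\|v\|.
\]
The infimum may be taken over smooth $\mu$. Indeed, if $\mu'$ is a smooth approximation to $\mu$, we can use $\mu'+\beta(\mu-\mu')$.

We use one more classical fact. If a bounded Beltrami differential $\mu$ on a hyperbolic surface $L$ annihilates $Q(L)$, then
\begin{equation}\label{eq:trivial}
\mu=\bar\partial V,\qquad |V|\le C\|\mu\|_\infty,
\end{equation}
for a continuous vector field $V$ on $L$. Here $|V|$ is hyperbolic length and $C$ is absolute. The field is the Cauchy transform of the lift of $\mu$, which vanishes on $\partial\D$. Conversely, $\beta(\bar\partial V)=0$ whenever $V$ and $\bar\partial V$ are bounded.

\subsection{Cotangent vectors and quadratic differentials}

The cotangent space is
\[
W=W(\LL)=\{\omega\in\CC^*:\omega\circ\beta=\omega\}.
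\]
Taking real parts identifies it with the real dual of $\BB$. Through $\mu\mapsto\mu_\xi(0)$, the space $\CC$ consists of the continuous functions on $\Xi$ that transform by a fixed character under rotations. Thus elements of $W$ are complex Radon measures on $\Xi$, the norm is total variation, and $|\omega|$ is rotation invariant.

For each leaf $L$, the pairing $\int_L\mu\varphi$ embeds $Q(L)$ isometrically in $W$. The measure attached to $\varphi$ has density $\varphi_\xi(0)$ with respect to Haar measure on the unit tangent bundle $UL$. Since the injectivity radius is bounded below, the hyperbolic norm of $\varphi$ is bounded and tends to zero at infinity in $L$.

Define
\[
k_\xi(\mu)=(\beta\mu)_\xi(0)=\frac3\pi\int_\D\mu_\xi\,dA .
\]
Then $k_\xi\in Q(L)$ is the Poincar\'e series of $\frac3\pi dz^2$, and $\xi\mapsto k_\xi$ is weak* continuous. As a measure, $k_\xi$ is the image of $\kappa(\gamma)\,d\gamma$ under $\gamma\mapsto\xi\gamma$, for a fixed $\kappa\in L^1(G)$. The equation $\omega\circ\beta=\omega$ reads
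\begin{equation}\label{eq:reproduce}
\omega=\int_\Xi k_\xi\,d\omega(\xi)=\omega*\kappa .
\end{equation}
Restriction to the invariant set $UL$ commutes with convolution. So $\omega|_{UL}$ is an integral of kernels of $L$ and belongs to $Q(L)$. Consequently $Q(L)$ is an $\ell^1$-summand of $W$.

From now on, no leaf is a closed surface of genus two.

\begin{lemma}\label{lem:separate}
Let $L$ be a leaf and $E$ an effective divisor on $L$ of degree at most three. Then $Q(L)\to K_L^{\otimes2}|_E$ is surjective.
\end{lemma}

\begin{proof}
Otherwise a nonzero functional on $K_L^{\otimes2}|_E$ annihilates $Q(L)$. It is the residue pairing with the principal part of a vector field having poles bounded by $E$. Extend this principal part to a compactly supported field $V_0$, smooth away from $E$. By Stokes' theorem, the smooth part of $\bar\partial V_0$ annihilates $Q(L)$. Subtracting the field given by \eqref{eq:trivial}, we obtain a nonzero meromorphic field $V$ with poles bounded by $E$. It is bounded outside a compact set.

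Put $u=\log|V|$. In the metric of curvature $-1$ we have $\Delta u\ge1$ away from the poles. Lift $u$ to a ball of radius $r$ in $\D$ whose image lies outside that compact set. There $u-2\log\cosh(\frac12\operatorname{dist})$ is subharmonic, where the distance is measured from the center. So the value of $u$ at the center is at most $C-2\log\cosh(r/2)$. Hence $u\to-\infty$ at infinity, and every set $\{u\ge t\}$ is compact.

For regular values $t$, Green's formula gives $\operatorname{area}\{u>t\}\le2\pi\deg E$. Therefore $\operatorname{area}(L)\le6\pi$. Since $L$ has no cusps, it is closed of genus two, a contradiction.
\end{proof}

\begin{lemma}\label{lem:kernels}
Each $k_\xi$ is nonzero, and kernels based at different points of $\LL$ are linearly independent. There is $c>0$ such that, at every point of every leaf $L$, some unit vector of $Q(L)$ has hyperbolic norm at least $c$.
\end{lemma}

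\begin{proof}
For $\varphi\in Q(L)$, let $\varphi^\flat$ be the bounded Beltrami differential on $L$ with lift $(1-|z|^2)^2\overline{\varphi_\xi}$. The formula for $\beta$ fixes it, so
\begin{equation}\label{eq:kernel}
\int_L\varphi^\flat k_\xi=\overline{\varphi_\xi(0)}.
\end{equation}
By Lemma~\ref{lem:separate}, kernels are nonzero, and two kernels at different points of one leaf are independent. Kernels on different leaves are mutually singular.

The function $\|k_\xi\|$ is positive and lower semicontinuous on $\Xi$, so $c_1\le\|k_\xi\|\le3$ for some $c_1>0$. By its definition, $k_\xi$ has mass less than $c_1/2$ outside a ball of fixed radius about its base point. By Cauchy--Schwarz, its hyperbolic $L^2$ norm is bounded below. Now take $\varphi=k_\xi$ in \eqref{eq:kernel}.
\end{proof}

\subsection{An $L^1$ projection lemma}

The following is the real form of the projection lemma of \cite[Section~2.3]{Ji}. We follow the proof given there, with the sign function in place of the kernel $\bar z/|z|$.

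\begin{lemma}\label{lem:projection}
Let $\nu$ be a finite measure, and let $A$ be a subspace of real $L^1(\nu)$ containing $1$. Let $\Pi:A\to A$ be a contractive projection with $\Pi1=1$. Let $\Gamma=(g_1,g_2,\dots)$ be a sequence of functions in its range. Then
\[
\Gamma_*(\eta\,\nu)=0\qquad\text{for all }\eta\in\ker\Pi .
\]
\end{lemma}

\begin{proof}
Let $g$ be in the range. For all $s\in\R$ outside a countable set, $s-g\ne0$ almost everywhere. The function $t\mapsto\|s-g+t\eta\|_1$ has a minimum at $t=0$, because $\Pi$ is contractive. Differentiating gives
\[
\int\operatorname{sgn}(s-g)\,\eta\,d\nu=0 .
\]
The distributional derivative of the left side in $s$ is $2g_*(\eta\nu)$, so this measure vanishes. Apply this to all finite linear combinations of the $g_j$. It follows that every finite-dimensional marginal of $\Gamma_*(\eta\nu)$ has zero Fourier transform.
\end{proof}

\section{Construction of the diffeomorphism}

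In this section $T:W\to W'$ is as in Theorem~\ref{thm:linear}.

\subsection{Reconstructing the leaves}

\begin{lemma}\label{lem:quasi}
For every $\omega\in W$, the measure $|\omega|$ is quasi-invariant under $G$.
\end{lemma}

\begin{proof}
Put $\gamma_z(\zeta)=(\zeta+z)/(1+\bar z\zeta)$. Let $\omega_z$ be $(1-|z|^2)^{-2}$ times the image of $\omega$ under $\xi\mapsto\xi\gamma_z^{-1}$. If $\omega=\varphi\in Q(L)$, then $\omega_z$ has density $\varphi_\xi(z)$, so it depends holomorphically on $z\in\D$. By \eqref{eq:reproduce}, the same holds for every $\omega\in W$ in the weak* sense. By local boundedness it then holds in norm.

Write $\omega_z=\sum_n f_nz^n\,\nu$, where $\nu$ is a finite measure chosen so that at almost every point some $f_n$ is nonzero. For almost every $\xi$, the series $\sum f_n(\xi)z^n$ converges on $\D$ and has only isolated zeros. By Fubini's theorem, $|\omega_z|$ is equivalent to $\nu$ for almost every $z$.

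Since $|\omega|$ is rotation invariant, its translate by $\gamma$ is equivalent to $\nu$ for almost every $\gamma\in G$. Given $\gamma_0$, choose $\gamma$ so that both $\gamma$ and $\gamma_0\gamma$ have this property. Translating back by $\gamma^{-1}$ proves the lemma.
\end{proof}

\begin{proposition}\label{prop:leaves}
For every leaf $L$ of $\LL$ there is a leaf $L'$ of $\LL'$ with $T(Q(L))=Q(L')$. The correspondence $L\mapsto L'$ is bijective.
\end{proposition}

\begin{proof}
Two measures $a,b$ are mutually singular if and only if $\|a\pm b\|=\|a\|+\|b\|$ for both signs. So $T$ preserves singularity. Put $Z=T(Q(L))$. Then $Z$ contains no two nonzero singular elements, and $W'=Z\oplus_1Z^c$ for some $Z^c$. We first note that
\begin{equation}\label{eq:band}
\omega\in Z,\quad\sigma\in W',\quad\sigma\ll|\omega|\quad\Longrightarrow\quad\sigma\in Z .
\end{equation}
Indeed, the $Z^c$-component of $\sigma$ is dominated by $|\sigma|$ and is singular to $\omega$.

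Fix $0\ne\omega\in Z$ and write $\omega=e|\omega|$ with $|e|=1$. For real $g\in L^1(|\omega|)$, define
\[
Jg=\int g(\xi)\,k_\xi\,d\omega(\xi)=(g\omega)*\kappa\in W'.
\]
By Lemma~\ref{lem:quasi}, $Jg\ll|\omega|$. Hence $J$ is a bounded operator into $Z$.

The space $Q(L)$ is separable. It is a dual space, because its unit ball is compact for locally uniform convergence. By the Dunford--Pettis theorem, every bounded operator from $L^1$ of a finite measure to a separable dual space has a Bochner density \cite[Chapter~III]{DU}. So $Jg=\int gH\,d|\omega|$ for a strongly measurable function $H$ with values in $Z$.

By Lusin's theorem, $H$ and $e$ are continuous on a compact set $K$ of positive measure. We may assume that $K$ is the support of $|\omega|$ restricted to $K$. For each tangent vector $v$,
\[
\re H(\xi)(v)=\re\bigl(e(\xi)k_\xi(v)\bigr)
\]
almost everywhere. Both sides are continuous on $K$, so they agree everywhere on $K$. Thus $e(\xi)k_\xi\in Z$ for $\xi\in K$, and $Z$ meets some $Q(L')$ nontrivially.

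By \eqref{eq:band}, $Q(L')\subset Z$. For $\sigma\in Z$, the measure $\sigma-\sigma|_{UL'}$ therefore lies in $Z$. It is singular to $Q(L')$, so it vanishes. Hence $Z=Q(L')$. Bijectivity follows by applying the same argument to $T^{-1}$.
\end{proof}

\subsection{Reconstructing the points}

\begin{proposition}\label{prop:points}
Let $L,L'$ be as above. There are a conformal or anticonformal bijection $h:L\to L'$ and a constant $c$ with $|c|=1$ such that $T\varphi=c\,h_*\varphi$ for all $\varphi\in Q(L)$.
\end{proposition}

\begin{proof}
For $\xi\in UL$, put $e_\xi(\varphi)=\re\varphi_\xi(0)$. With Haar measure suitably normalized, $\|\varphi\|=\int_{UL}|e_\xi(\varphi)|\,d\xi$. For $x\in L$, the functionals $e_\xi$ based at $x$ span a real two-plane $P_x\subset Q(L)^*$, which varies norm-continuously with $x$. By Lemma~\ref{lem:separate}, the planes at any three distinct points are independent. We use the same notation for $L'$.

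\smallskip
\textbf{The projection.} Regard $Q(L)\oplus_1Q(L')$ as a subspace of real $L^1(UL\sqcup UL')$. The map
\[
(\varphi,\psi)\longmapsto\tfrac12\bigl(\varphi+T^{-1}\psi,\ T\varphi+\psi\bigr)
\]
is a norm-one projection onto the graph of $T$. Choose a dense sequence $\varphi_0,\varphi_1,\dots$ in $Q(L)$ with $\varphi_0\ne0$. Divide all functions by the function $(\varphi_0,T\varphi_0)$, and use its absolute value as the density of a measure $\nu$. Lemma~\ref{lem:projection} then applies to the ratio map
\[
\Gamma(\xi)=\Bigl(\frac{e_\xi(\varphi_j)}{e_\xi(\varphi_0)}\Bigr)_j\ \text{ on }UL,\qquad
\Gamma(\xi')=\Bigl(\frac{e_{\xi'}(T\varphi_j)}{e_{\xi'}(T\varphi_0)}\Bigr)_j\ \text{ on }UL'.
\]
The kernel element $(\varphi_0,-T\varphi_0)$ becomes the function equal to $1$ on $UL$ and $-1$ on $UL'$. Therefore
\begin{equation}\label{eq:equi}
\Gamma_*(\nu|_{UL})=\Gamma_*(\nu|_{UL'}).
\end{equation}
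The image of $UL'$ under $\Gamma$ is $\sigma$-compact, hence Borel. So for almost every $\xi\in UL$ there is $\xi'\in UL'$ such that $e_\xi$ is proportional to $e_{\xi'}\circ T$.

\smallskip
\textbf{The map.} For almost every $x\in L$, we can choose three such $\xi$ based at $x$ whose functionals are pairwise nonproportional. They satisfy a linear relation with all coefficients nonzero, and so do their partners. By independence of the planes, the three partners have a common base point $h(x)$. Thus
\begin{equation}\label{eq:planes}
P_x=P_{h(x)}\circ T,
\end{equation}
and this equation determines $h(x)$.

Suppose $x_n\to x$ and every $h(x_n)$ is defined. Suitable unit vectors in $P_{h(x_n)}$ then converge in norm. If a subsequence of $h(x_n)$ left every compact set, these vectors would tend weak* to zero along it. This follows from the lower bound in Lemma~\ref{lem:kernels} and the decay of elements of $Q(L')$ at infinity. So $h(x_n)$ stays in a compact set, and every limit point satisfies \eqref{eq:planes} for $x$. Hence $h$ is everywhere defined and continuous. By symmetry it is a homeomorphism.

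\smallskip
\textbf{Conformality.} Fix $x\in L$. By Lemma~\ref{lem:separate}, there is a real four-dimensional subspace $N\subset Q(L')$ that maps isomorphically onto the $1$-jets at $h(x)$. The map sending $y\in L'$ to $\{\psi\in N:\psi(y)=0\}$ is then an immersion into a Grassmannian near $h(x)$. Its composition with $h$ is smooth, by \eqref{eq:planes}. Thus $h$ is smooth, and likewise $h^{-1}$.

In local coordinates, \eqref{eq:planes} says that $(T\varphi)(h(x))=A_x\varphi(x)$, where $A_x$ is an invertible real-linear map of $\C$ depending smoothly on $x$. If $\varphi(x)=0$, differentiation gives
\[
d(T\varphi)_{h(x)}=A_x\circ d\varphi_x\circ(dh_x)^{-1}.
\]
The left side is complex-linear, and $d\varphi_x$ can be any complex scalar. Hence $A_x$ normalizes the complex scalars. It follows that $A_x$ and $dh_x$ are both complex-linear or both antilinear. Since $L$ is connected, the same alternative holds everywhere.

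Replacing $L'$ by its mirror image if necessary, we obtain $T\varphi=a\,h_*\varphi$ for a holomorphic function $a$ independent of $\varphi$. The value of $\Gamma$ determines the base point. So \eqref{eq:equi} gives $\int_E|\varphi_0|=\int_{h(E)}|T\varphi_0|$ for all compact $E\subset L$. Hence $|a|=1$, and $a$ is constant.
\end{proof}

\subsection{Reconstructing the topology}

\begin{proof}[Proof of Theorem~\ref{thm:linear}]
The two propositions give a bijection $h:\LL\to\LL'$ that is an isometry on each leaf. It satisfies
\[
Tk_\xi=c\,k_{h\xi},\qquad T(ik_\xi)=\pm i\,Tk_\xi ,
\]
where $|c|=1$ and the sign records whether $h$ preserves the orientation of the leaf.

Let $x_\alpha\to x$ be a net with $h(x_\alpha)\to x'$. Pass to a subnet along which unit tangent vectors at $x_\alpha$, their images, the constants $c$ and the signs all converge. Since $T$ is weak* continuous, we obtain $Tk_\xi=c\,k_{\xi'}$ with $\xi$ based at $x$ and $\xi'$ based at $x'$. Lemma~\ref{lem:kernels} gives $x'=h(x)$. As $k_\xi\ne0$, it also shows that the limiting sign is the sign at $x$.

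Thus $h$ is a homeomorphism and the sign is locally constant. Being a leafwise isometry, $h$ carries small plaques into plaques. Cauchy's estimates show that $h$ and $h^{-1}$ are smooth.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}

We first treat holomorphic maps. Connectedness of the laminations is not needed here.

\begin{proposition}\label{prop:holomorphic}
Let $F$ be a holomorphic map from a connected open subset of $\TT(\LL)$ to $\TT(\LL')$. Suppose that its derivative at every point is a surjective isometry for the Teichm\"uller norms. Then $F$ is induced by an orientation-preserving diffeomorphism.
\end{proposition}

\begin{proof}
Change base points so that $F(0)=0$. After composing with the conformal diffeomorphism given by Theorem~\ref{thm:linear}, we may assume that $\LL'=\LL$ and that $dF_0^*$ acts on each $Q(L)$ by a scalar. We show that $F$ is the identity.

Fix $a\in\BB$ with $\|a\|_\infty\le1$. For $|t|<\varepsilon$, put $\mu_t=ta$ and $\nu_t=F(ta)$. These are small elements of $\BB$, and by \eqref{eq:bers} they represent themselves. Fix a leaf $L$ and a covering $u_\xi:\D\to L$. Let $w_t$ and $v_t$ be the quasiconformal maps with coefficients $(\mu_t)_\xi$ and $(\nu_t)_\xi$, conformal outside $\D$ and of the form $z+O(1/z)$ at infinity. They depend holomorphically on $t$. Let $L_t$ and $L'_t$ be the quotients of $w_t(\D)$ and $v_t(\D)$ by the deformed deck groups.

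A differential $\varphi\in Q(L_t)$ is a covector at $[\mu_t]$. Its composition with $d\Phi_{\mu_t}$ is the element of $\CC^*$ given by integration over $L$ against
\[
\widehat\varphi=(\varphi\circ w_t)\,(\partial w_t)^2 .
\]
We use the same notation for $L'_t$, with $v_t$ in place of $w_t$.

For a polynomial $f$, let $\psi^f_t\in Q(L'_t)$ be the Poincar\'e series of $f\,dz^2$ on $v_t(\D)$. These series are dense in $Q(L'_t)$ and jointly holomorphic in $(t,z)$. The functional $\widehat\psi^f_t$ is norm-holomorphic in $t$. Hence so is
\[
A^f_t=(dF_{\mu_t}^*\psi^f_t)\circ d\Phi_{\mu_t}\in\CC^* .
\]
By Theorem~\ref{thm:linear}, all the $A^f_t$ with a given $t$ are carried by one leaf. Norm continuity makes this leaf locally constant in $t$, so it is $L$. The same theorem gives
\begin{equation}\label{eq:family}
A^f_t=c_t\,\widehat{h_t^*\psi^f_t},\qquad |c_t|=1,
\end{equation}
where $h_t:L_t\to L'_t$ is conformal and $h_0=\mathrm{id}$.

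\smallskip
\textbf{Continuity in $t$.} Regard the $h_t$ as uniformly quasiconformal self-maps of $L$. Up to bounded factors, they carry $|A^f_t|$ to $|\widehat\psi^f_t|$, and both vary continuously in $L^1(L)$. So, as $t\to t_0$, the image of a fixed disc keeps meeting a fixed compact set. The family is therefore normal, and its limits are conformal maps $L_{t_0}\to L'_{t_0}$. Every limit satisfies \eqref{eq:family} for all $f$, with some constant. By Lemma~\ref{lem:separate} it equals $h_{t_0}$. Thus $h_t$ is continuous in $t$, and so is $c_t$.

Choose continuous lifts $H_t:w_t(\D)\to v_t(\D)$ with $H_0=\mathrm{id}$.

\smallskip
\textbf{Holomorphy in $t$.} The function $A^f_t(z)$ is jointly continuous, and it is holomorphic in $t$ as an $L^1$-valued map. By Morera's theorem it is holomorphic in $t$ for each $z\in\D$. Put $p(t)=H_t(w_t(z))$. Then
\[
\frac{\psi^f_t}{\psi^g_t}\bigl(p(t)\bigr)=\frac{A^f_t(z)}{A^g_t(z)}.
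\]
Given $t_0$, Lemma~\ref{lem:separate} lets us choose $f,g$ so that the ratio on the left is a local coordinate at $p(t_0)$. By the implicit function theorem, $p$ is holomorphic.

\smallskip
\textbf{Boundary values.} Each $H_t$ extends to a homeomorphism of closed quasidiscs. For $\zeta\in\partial\D$, the function $b(t)=H_t(w_t(\zeta))$ is a bounded pointwise limit of holomorphic functions, so it is holomorphic. It takes values in $v_t(\partial\D)$. Hence $b(t)-v_t(z)$ never vanishes when $z\in\D$.

Let $z\to\zeta$. The limit $b(t)-v_t(\zeta)$ vanishes at $t=0$, so by Hurwitz's theorem it vanishes identically. Thus $H_t$ and $v_t\circ w_t^{-1}$ agree on $w_t(\partial\D)$. Using the first map inside this curve and the second outside, we obtain a homeomorphism of the sphere that is conformal off a quasicircle. It is a M\"obius map, so $\Phi(\mu_t)=\Phi(\nu_t)$ on $L$.

Since $L$ and $a$ were arbitrary, $F$ is the identity near $0$. The identity theorem finishes the proof.
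\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Proposition~\ref{prop:C1}, $F$ is $C^1$ and each $dF_x$ is a surjective real-linear isometry. The spaces $Q(L)$ separate tangent vectors, and $\LL$ is connected. So Theorem~\ref{thm:linear} shows that $dF_x$ is complex-linear or antilinear. By continuity, the alternative does not depend on $x$. After replacing $\LL'$ by its mirror image if necessary, $F$ is holomorphic, and Proposition~\ref{prop:holomorphic} gives $h$.

For uniqueness, suppose that a self-diffeomorphism acts as the identity on an open set. After a change of base point it fixes $0$, so it differs by a trivial diffeomorphism from a conformal automorphism $g$. Since $g$ acts trivially on $W$, we have $k_{g\xi}=k_\xi$ for all $\xi$. Lemma~\ref{lem:kernels} gives $g=\mathrm{id}$.
\end{proof}

\section{Proof of Theorem~\ref{thm:ladder}}

For an infinite set $A$, let $A^*$ be the space of nonprincipal ultrafilters on $A$. Let $\sigma$ denote the shift on $\Z^*$ and on $\N^*$. We use two results.
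\begin{itemize}
\item (Shelah \cite{Sh}) It is consistent with ZFC that all automorphisms of $\mathcal P(\N)/\mathrm{fin}$ are trivial. This means that every homeomorphism of $\N^*$ is induced by a bijection between cofinite subsets of $\N$.
\item (Brian \cite{Br}) Under the continuum hypothesis, there is a homeomorphism $\theta$ of $\N^*$ with $\theta\sigma=\sigma^{-1}\theta$.
\end{itemize}

\subsection{The lamination at infinity}

Let $s$ generate the deck group of $R$. Let $\overline\LL$ be the quotient of $R\times(\Z\cup\Z^*)$ by $(sp,\omega)\sim(p,\sigma\omega)$, where $\Z\cup\Z^*$ is the Stone--\v Cech compactification. This is a compact hyperbolic lamination containing $R$ as a dense open leaf. Its continuous functions are exactly the bounded uniformly continuous functions on $R$.

Put $\LL=\overline\LL\setminus R$. The point $(p,\omega)$ is the limit of $s^np$ along $\omega$. Every leaf of $\LL$ is a copy of $R$. It has a distinguished \emph{outward} end, which is the positive end when $\omega\in\N^*$ and the negative end otherwise.

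The Bers map identifies $AT(R)$ biholomorphically with a domain in the quotient of the bounded harmonic Beltrami differentials on $R$ by those vanishing at infinity \cite{EGL,EMS}. Restriction to $\LL$ identifies this quotient with $\BB(\LL)$. For surjectivity, extend a differential to $\overline\LL$ by Tietze's theorem and apply $\beta$.

The two domains correspond. Every class in $\TT(R)$ has a Douady--Earle representative with bounded derivatives, which extends smoothly to $\overline\LL$. Conversely, every smooth coefficient on $\LL$ has a continuous extension of the same norm. Hence
\[
AT(R)=\TT(\LL)
\]
as complex manifolds.

A quasiconformal map $f$ between neighborhoods of infinity is uniformly continuous near infinity, and so is its inverse. It therefore induces a homeomorphism $\hat f$ of $\LL$. On each leaf, $\hat f$ is a limit of translates of $f$, so it is quasiconformal. Passing to limits of normalized solutions of the Beltrami equation gives
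\begin{equation}\label{eq:leafwise}
(f^*x)|_L=\hat f^*\bigl(x|_{\hat f(L)}\bigr)\quad\text{in }\TT(L),\qquad x\in AT(R).
\end{equation}

\begin{lemma}\label{lem:kobayashi}
Every biholomorphic automorphism of $\TT(\LL)$ is induced by an orientation-preserving diffeomorphism of $\LL$.
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:holomorphic}, it suffices to show that the Teichm\"uller norm equals the Kobayashi norm at each point. We take that point as base point. The discs $t\mapsto[t\mu]$ show that the Kobayashi norm of $v$ is at most $\|v\|$. The restrictions $\TT(\LL)\to\TT(L)$ are holomorphic, and the two norms agree on $\TT(L)$ \cite{GL}. So it is enough to prove that $\|v\|\le1$ whenever all restrictions $v|_L$ have Teichm\"uller norm less than $1$.

By \eqref{eq:trivial}, each leaf carries a vector field $V_L$ with $|V_L|\le C$ and $\|v+\bar\partial V_L\|_\infty<1$. On any compact part of the leaf, we may mollify $V_L$ and keep these bounds, after increasing $C$.

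Choose a smooth function $y:R\to\R$ with $y\circ s=y+1$. For $m\ge1$, the formula $(p,\omega)\mapsto y(p)+(\omega\bmod m)$ defines a smooth map $\LL\to\R/m\Z$. Cover the circle by two arcs. The preimage of each is a product of a relatively compact subset of $R$ with $(m\Z)^*$.

On such a product, the field chosen on one leaf also works on nearby leaves. A finite clopen partition of $(m\Z)^*$ therefore gives a smooth field $V_i$ over the $i$th arc, with $|V_i|\le2C$ and $|v+\bar\partial V_i|<1$. Take a partition of unity $\chi_1,\chi_2$ on the circle with derivatives $O(1/m)$, and put $V=\chi_1V_1+\chi_2V_2$. Then
\[
\beta(v+\bar\partial V)=v,\qquad\|v+\bar\partial V\|_\infty\le1+O(1/m).
\]
Letting $m\to\infty$ gives $\|v\|\le1$.
\end{proof}

\subsection{The two models}

\begin{proof}[Proof of Theorem~\ref{thm:ladder}(1)]
Let $h$ be the diffeomorphism given by Lemma~\ref{lem:kobayashi}. Cover $\LL$ by finitely many boxes $U\times A^*$ on which
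\[
h(z,\omega)=(h_\omega(z),\tau(\omega)).
\]
Here $\tau$ is a homeomorphism onto a clopen subset of $\Z^*$, and the $h_\omega$ take values in a fixed coordinate disc. By hypothesis, $\tau$ is induced by an injection $\tau_0$ defined on a cofinite subset of $A$. Extend the continuous map $\omega\mapsto h_\omega$, with values in the Banach space $C^1(\overline U)$, to $A\cup A^*$. For all large $n\in A$ we obtain local lifts
\[
s^nz\longmapsto s^{\tau_0(n)}h_n(z).
\]

Two injections that send an ultrafilter to the same ultrafilter agree on a member of it. Hence, on overlaps, the $C^1$ distance between two local lifts tends to zero at infinity. Patch the lifts by hyperbolic centers of mass, using a partition of unity with bounded derivatives. The result is a map $f$, defined near infinity, that converges to $h$ along $\LL$ together with its first derivatives.

Construct $g$ from $h^{-1}$ in the same way. By the same fact about injections, $g\circ f$ and $f\circ g$ tend to the identity in $C^1$ at infinity. The injectivity radius is bounded below, so both are injective near infinity and cover a neighborhood of infinity. Thus $f$ restricts to a quasiconformal homeomorphism between neighborhoods of infinity, and $\hat f=h$. By \eqref{eq:leafwise}, it induces the given automorphism.
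\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ladder}(2)]
The hyperelliptic involution lifts to a conformal automorphism $\rho$ of $R$ with $\rho s=s^{-1}\rho$. With $\theta$ as in Brian's theorem, put
\[
h(p,\omega)=(\rho p,\theta\omega)\qquad(\omega\in\N^*),
\]
and let $h$ be the identity on the rest of $\LL$. This respects the relation $(sp,\omega)\sim(p,\sigma\omega)$. So $h$ is a conformal automorphism of $\LL$, and $h_*$ is a biholomorphic automorphism of $AT(R)$. Let $L$ be a leaf with $\omega\in\N^*$. Then $h$ sends the outward end of $L$ to the inward end of $h(L)$.

Suppose that $h_*$ is induced by a quasiconformal map $f$ near infinity. By \eqref{eq:leafwise} with $x=0$, the map $\hat f|_L$ is homotopic to a conformal map $g$. Then $g^*(x|_{g(L)})=h^*(x|_{h(L)})$ for all $x$. Differentiating at $0$ gives $g_*\varphi=h_*\varphi$ in $W$ for all $\varphi\in Q(L)$. By Lemma~\ref{lem:kernels}, $g=h|_L$. So $\hat f$ also sends the outward end of $L$ to an inward end.

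This is impossible. Let $c$ be a closed curve separating the two ends of $R$. For large $n$, the map $f$ sends the side of $s^nc$ away from the origin to the side of $f(s^nc)$ away from the origin. The curves $f(s^nc)$ have bounded diameter. Points far from $s^nc$ have images far from $f(s^nc)$, uniformly in $n$. In the limit, $\hat f$ sends outward ends to outward ends.
\end{proof}

\appendix
\section{Differentiability of isometries}

We identify $\TT(\LL)$ with its Bers image. All norms without a subscript are Teichm\"uller norms.

\begin{lemma}\label{lem:metric}
There is an absolute constant $C$ such that, for small $r$ and $\|a\|,\|b\|\le r$,
\[
\bigl|\,d(a,b)-\|a-b\|\,\bigr|\le Cr^2 .
\]
\end{lemma}

\begin{proof}
By \eqref{eq:bers} and Cauchy's estimates, $d\Phi=\beta+O(r)$ on a ball of radius $O(r)$ in $\CC$.

Choose a smooth $\mu$ with $\beta\mu=b-a$ and $\|\mu\|_\infty\le\|b-a\|+r^2$. Then $\Phi(a+\mu)=b+O(r^2)$. By the contraction principle, there is $e\in\BB$ of size $O(r^2)$ with $\Phi(a+\mu+e)=b$. This gives $d(a,b)\le\|a-b\|+O(r^2)$.

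Conversely, let $\nu$ be a representative of $b$ that realizes the distance to the representative $a$ up to $r^2$. Then $\|\nu\|_\infty=O(r)$ and $\|\nu-a\|_\infty\le d(a,b)+O(r^2)$. Since $b-a=\beta(\nu-a)+O(r^2)$, the reverse inequality follows.
\end{proof}

The next proof is a quantitative form of the reflection argument for the Mazur--Ulam theorem \cite{Va}. Stability estimates of this kind go back to Gevirtz \cite{Ge}.

\begin{proposition}\label{prop:C1}
An isometry $F$ between open subsets of $\TT(\LL)$ and $\TT(\LL')$ is $C^1$. Its derivative at each point is a surjective real-linear isometry.
\end{proposition}

\begin{proof}
Change base points so that $F(0)=0$. Fix $a,b$ of norm at most $r$, and let $m=(a+b)/2$. By Lemma~\ref{lem:metric}, both $F$ and $F^{-1}$ change norm distances by at most $\varepsilon=C'r^2$ on the ball of radius $100r$. Put
\[
\delta_0=\bigl\|F(m)-\tfrac12(F(a)+F(b))\bigr\|,\qquad
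\Lambda(t)=\{x:\|x-a\|\le t,\ \|x-b\|\le t\}.
\]
Let $\rho_0$ and $\rho$ be the point reflections in $\frac12(F(a)+F(b))$ and in $m$. Define
\[
f_1=F^{-1}\rho_0F,\qquad f_{n+1}=f_n\,\rho\,f_n .
\]

Put $\varepsilon_n=2^n\varepsilon$, and consider only $n$ with $\varepsilon_n\le r$. By induction, $f_n$ is defined on $\Lambda(10r-\varepsilon_n)$, exchanges $a$ and $b$, and changes distances by at most $\varepsilon_n$. It is an involution wherever its square is defined. Hence $\delta_n=\|f_n(m)-m\|$ satisfies $\delta_n\le3r$ and
\[
\delta_{n+1}=\|f_n(\rho f_nm)-f_n(f_nm)\|\ge2\delta_n-\varepsilon_n .
\]
Likewise $\delta_1\ge2\delta_0-\varepsilon$. Thus $\delta_0\le3r2^{-n}+n\varepsilon$. Taking $n$ as large as allowed gives $\delta_0=O(r^2\log(1/r))=O(r^{3/2})$.

With $b=0$, this estimate shows that $A(a)=\lim2^nF(2^{-n}a)$ exists and that
\begin{equation}\label{eq:taylor}
F(a)=A(a)+O(\|a\|^{3/2}).
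\end{equation}
With general $b$, it shows that $A$ is additive. By Lemma~\ref{lem:metric}, $A$ is isometric, and hence real-linear. The same construction for $F^{-1}$ gives its inverse.

The constants in \eqref{eq:taylor} are locally uniform in the base point. By \eqref{eq:bers}, changes of base point are holomorphic maps from a unit ball into a ball of radius $3$, so their second derivatives near $0$ are uniformly bounded. In fixed charts we therefore have
\[
F(x+u)=F(x)+dF_x(u)+O(\|u\|^{3/2}),
\]
locally uniformly in $x$. Let $x$ and $x'$ be nearby points, and compare the expansions at $x$ and $x'$ for $\|u\|=\|x-x'\|$. This gives $\|dF_x-dF_{x'}\|=O(\|x-x'\|^{1/2})$.
\end{proof}

\end{document}
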